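\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\Pd}{\dim_{\mathrm{P}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vis}{\mathrm{Vis}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
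\newtheorem{remark}[equation]{Remark}

\title[Visible parts]{Sharp bounds for the dimension of visible parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} I prove that the directions in which the visible part of a compact set $K \subset \R^{n}$ has Hausdorff dimension at least $t$ form a set of dimension at most $2(n-1) + \Pd K - 2t$. In particular, almost all visible parts have dimension at most $(n - 1 + \Pd K)/2$. Both bounds are sharp. I also disprove the visibility conjecture for Ahlfors regular sets and for planar continua. \end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix $n \geq 2$, a compact set $K \subset \R^{n}$, and a direction $e \in S^{n-1}$. The \emph{visible part of $K$ in direction $e$} is
\[ \vis_{e}(K) := \{x \in K : x + re \notin K \text{ for all } r > 0\}. \]
Write $\Hd$ and $\Pd$ for Hausdorff and packing dimension. The Marstrand--Mattila projection theorem gives $\Hd \vis_{e}(K) \geq \min\{\Hd K, n-1\}$ for almost every $e$, and the \emph{visibility conjecture} predicted equality. The prediction is correct for quasicircles and graphs of continuous functions \cite{JJMO}, for fractal percolation \cite{AJJRS}, and for certain self-similar and self-affine sets \cite{FF,Ro}.

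For arbitrary compact sets, the following is known about $\Hd \vis_{e}(K)$ for almost every $e$.
\begin{itemize}
\item Orponen \cite{O23} proved the upper bound $n - \tfrac{1}{50n}$, and D\k{a}browski \cite{Da} lowered it to $n - \tfrac{1}{6}$.
\item Orponen and Rutar \cite{OR} obtained $\tfrac{3}{2}$ in the plane, and He, Jian and Liang \cite{HJL} deduced $n - \tfrac{1}{2}$ in $\R^{n}$.
\item Orponen \cite{O26} constructed a planar set whose visible parts have dimension at least $\tfrac{3}{2}$ in all directions. So the conjecture is false, and $n - \tfrac{1}{2}$ is the best bound that depends on $n$ alone.
\end{itemize}
These results do not say how the bound improves when $K$ is smaller, or how many directions can violate it. The main result of this paper answers both questions. Let
\[ E_{t}(K) := \{e \in S^{n-1} : \Hd \vis_{e}(K) \geq t\}. \]

\begin{thm}\label{main} Let $K \subset \R^{n}$ be compact, $n \geq 2$, and let $s := \Pd K$. Then
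\begin{equation}\label{exc} \Hd E_{t}(K) \leq 2(n-1) + s - 2t, \qquad 0 \leq t \leq s. \end{equation}
In particular,
\begin{equation}\label{ae} \Hd \vis_{e}(K) \leq \frac{n - 1 + s}{2} \quad \text{for $\calH^{n-1}$ a.e. } e \in S^{n-1}. \end{equation}
\end{thm}

Since $s \leq n$, the bound $n - \tfrac{1}{2}$ is a special case of \eqref{ae}, and \eqref{ae} is strictly better whenever $s < n$. For every compact set, \eqref{exc} also gives $\Hd E_{t}(K) \leq 3n - 2 - 2t$ for $t \leq n$. In the plane, the case $t = s$ of \eqref{exc} is related to a result from \cite{O14}: the directions with $\vis_{e}(K) = K$ have dimension at most $2 - \Hd K$. The estimate \eqref{exc} is sharp in the whole range where it is non-trivial:

\begin{thm}\label{sharp} Let $n - 1 < t \leq s \leq n$ and $2t \geq n - 1 + s$. There is a compact set $K \subset \R^{n}$ with $\Pd K = s$ for which \eqref{exc} is an equality. If $2t = n - 1 + s$, then $E_{t}(K)$ has non-empty interior. \end{thm}

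The counterexample in \cite{O26} is neither connected nor Ahlfors regular, and \cite[Problem 1]{O26} asks whether the conjecture survives under either hypothesis. Recall that a compact set $K$ is \emph{$s$-regular} if it carries a measure $\mu$ with $\mu(B(x,r)) \sim r^{s}$ for $x \in K$ and $0 < r \leq \diam K$. For such sets, with $s > n - 1$, D\k{a}browski \cite{Da} proved that
\begin{equation}\label{regular} \Hd \vis_{e}(K) \leq s - c(s - n + 1) \quad \text{for a.e. } e \in S^{n-1} \end{equation}
with $c = 1/(3 + \sqrt{6})$. In the plane, Li and Taylor \cite{LT} improved this to $c = 1/(3 + \sqrt{8 - 2s}) \leq \tfrac{1}{5}$. The conjecture corresponds to $c = 1$, and Theorem \ref{main} gives $c = \tfrac{1}{2}$. It turns out that $\tfrac{1}{2}$ is the optimal constant. For planar sets, I write $\vis_{\sigma}(K)$ for the visible part in the direction of $(1,\sigma)$.

\begin{thm}\label{thmRegular} For every $s \in (1,2]$, there are $t > 1$ and a compact $s$-regular set $K \subset \R^{2}$ such that $\Hd \vis_{\sigma}(K) \geq t$ for all $\sigma \in [0,1)$. Given $\varepsilon \in (0,\tfrac{1}{2})$, one can take $t = 1 + (\tfrac{1}{2} - \varepsilon)(s - 1)$ whenever $s$ is close enough to $1$. \end{thm}

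For planar continua $K$ with $\Hd K > 1$, O'Neil \cite{ON} showed that the parts visible from almost all \emph{points} have strictly smaller dimension than $K$. Nevertheless, the conjecture fails for continua too.

\begin{thm}\label{thmConnected} There are $t > 1$ and a compact connected set $K \subset \R^{2}$ such that $\Hd \vis_{\sigma}(K) \geq t$ for all $\sigma \in [0,1)$. \end{thm}

\begin{remark}\label{product} Planar examples transfer to $\R^{n}$ by taking products. Indeed, if $e$ is a positive multiple of $(1,\sigma,v)$ with $v \in \R^{n-2}$, then
\[ \vis_{\sigma}(K) \times [0,1]^{n-2} \subset \vis_{e}(K \times [0,1]^{n-2}). \]
Thus $\tfrac{1}{2}$ is the largest constant for which \eqref{regular} holds for all $s > n - 1$, in every dimension $n$. I do not know the best bound for $s$-regular sets with $s$ \emph{fixed}, nor the best bound for planar continua. The conjecture for general self-similar sets also remains open. \end{remark}

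\subsection{Some words on the proofs} The proof of Theorem \ref{main} keeps the basic idea of \cite{O23}. A ray which passes near a lot of mass, but misses $K$, forces a projected measure to have a large high-frequency part, and this is rare by the $L^{2}$ estimate behind Falconer's exceptional set bound \cite{F82}. As in \cite{Da}, that estimate is used on average over the directions. Two further ingredients give the sharp result. First, the measure which does the blocking is an average of Frostman measures on the visible parts themselves. Second, each bad ray is examined at the first scale where the high-frequency part is large. At that scale, the same quantity which shows that the ray is bad also controls the number of visible points near it.

The example for Theorem \ref{sharp} shares its mechanism with \cite{O26}: one piece of $K$ at a time is thinned out, so that a large family of lines can pass through it. In \cite{O26} the thinning comes from a lattice. Here it comes from restrictions on binary digits, which also keep the packing dimension under control.

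Theorems \ref{thmRegular} and \ref{thmConnected} rest on a different observation. In the unit square, one can arrange thin parallelograms so that, for every slope, those which are aligned with that slope and unobstructed have very large total length. A self-affine iteration turns this gain in length into a gain in dimension. Logunov and Zakharov \cite{LZ} used a self-affine iteration of point-line pairs in a similar spirit for the minimal distance problem. I use two arrangements. One is made of combs. The other is a Venetian blind in the tradition of Davies \cite{Dav} and Falconer \cite{F86}, written in terms of digits as in Sawyer \cite{Sa}.

\section{Proof of the main result}

The bound \eqref{ae} is trivial if $s \leq n - 1$. Otherwise it follows from \eqref{exc}, applied with $t > (n - 1 + s)/2$. So it suffices to prove \eqref{exc}.

Suppose that \eqref{exc} fails. After decreasing $t$ a little, we find $\alpha \in (0,n-1)$ such that the set $\{e : \Hd \vis_{e}(K) > t\}$ has dimension $> \alpha$, and
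\[ \gamma := 2t - s - 2(n-1) + \alpha > 0. \]
Write $\kappa := n - 1 - \alpha$ and $\varepsilon := \gamma/10$. Since $t \leq s$, we have
\begin{equation}\label{room} t - (n-1) \geq t - (n-1) - \kappa \geq \gamma. \end{equation}
After passing to a cap of directions and applying a similarity, we may assume that $K \subset [0,1)^{n}$, and that the directions in question are those of the vectors $(\sigma,1)$, where $\sigma \in \R^{n-1}$ and $|\sigma| \leq 1$. Denote the corresponding visible parts by $V_{\sigma}$, and let
\[ \pi_{\sigma}(y',y_{n}) := y' - y_{n}\sigma, \qquad (y',y_{n}) \in \R^{n-1} \times \R. \]
A measure $\nu$ is called \emph{$d$-Frostman} if $\nu(B(x,r)) \leq Cr^{d}$ for some $C$ and all open balls.

We begin by choosing measures. The set $\{(\sigma,x) : x \in V_{\sigma}\}$ is Borel, because its complement in $\{|\sigma| \leq 1\} \times K$ is the union of the closed sets
\[ \{(\sigma,x) : x + r(\sigma,1) \in K \text{ for some } r \in [1/j,j]\}, \qquad j \in \N. \]
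Hence, for each $C \in \N$, the pairs $(\sigma,\nu)$ such that $\nu$ is a probability measure on $K$, is $t$-Frostman with constant $C$, and satisfies $\nu(V_{\sigma}) = 1$, form a Borel set. The projections of these Borel sets to the $\sigma$-variable are analytic. By Frostman's lemma, they cover $\{\sigma : \Hd V_{\sigma} > t\}$. One of them therefore has dimension $> \alpha$, and carries an $\alpha$-Frostman probability measure $\lambda$, by Frostman's lemma for analytic sets \cite[Appendix B]{BP}. The Jankov--von Neumann theorem \cite[Theorem 18.1]{Ke} says that a Borel subset of a product of Polish spaces has a universally measurable section over its projection. We obtain a $\lambda$-measurable family of uniformly $t$-Frostman probability measures $\mu_{\sigma}$ with $\mu_{\sigma}(V_{\sigma}) = 1$. Set
\[ \mu := \int \mu_{\sigma} \, d\lambda(\sigma). \]

Let $d$ be the supremum of the exponents $d'$ such that $\mu|_{G}$ is $d'$-Frostman for some Borel set $G$ with $\mu(G) > 0$. Then $t \leq d \leq n$. Choose $G$ for $d' = d - \varepsilon$, and replace $\mu$ and all the $\mu_{\sigma}$ by their restrictions to $G$. Thus $\mu = \int \mu_{\sigma} \, d\lambda$ is non-zero and $(d - \varepsilon)$-Frostman. In the rest of this section, $\delta,r,\rho \in (0,1]$ are dyadic, and implicit constants do not depend on them or on $\sigma$.

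For $\mu$ almost every $x$, we have $\mu(B(x,\delta)) \geq \delta^{d + \varepsilon}$ for infinitely many $\delta$. Otherwise some non-zero restriction of $\mu$ would be $(d + \varepsilon)$-Frostman. Also, for $\mu$ almost every $x$, we have $\mu(B(x,r)) \geq r^{s + \varepsilon}$ for all small $r$. Indeed, $K$ is a countable union of compact sets of upper box dimension $< s + \varepsilon/2$. In each of them, the points violating this inequality at scale $r$ have measure $\lesssim r^{\varepsilon/2}$, and the Borel--Cantelli lemma applies. Consequently, $\mu$ almost every point lies in infinitely many of the sets
\[ G_{\delta} := \{x \in K : \mu(B(x,\delta)) \geq \delta^{d + \varepsilon} \text{ and } \mu(B(x,r)) \geq r^{s + \varepsilon} \text{ for all } r \leq \delta\}. \]
We will reach a contradiction with the Borel--Cantelli lemma by proving that
\begin{equation}\label{goal} \mu(G_{\delta}) \lesssim \delta^{\varepsilon}, \qquad \delta \leq \tfrac{1}{2}. \end{equation}

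Fix $\delta$. Let $\varphi \geq 0$ be a Schwartz function on $\R^{n-1}$ with $\varphi \geq 1$ on $B(0,3n)$ and with $\hat{\varphi}$ compactly supported. Write $\varphi_{r} := r^{-(n-1)}\varphi(\cdot/r)$. For $h \in \delta\Z$ and $r \leq \delta$, define
\[ A_{r}^{h}(\sigma,u) := [\varphi_{r} \ast \pi_{\sigma}(\mu|_{\{y_{n} \geq h\}})](u), \qquad u \in \R^{n-1}. \]
Let $\calD_{r}$ be the dyadic cubes of side-length $r$ in $\R^{n-1}$. For $r < \delta$ and $T \in \calD_{r}$, put
\[ D_{r}(\sigma,T) := \sup_{h \in \delta\Z} \, \sup_{u \in T} |A_{r}^{h}(\sigma,u) - A_{2r}^{h}(\sigma,u)|, \]
and write $D_{r}(\sigma,u) := D_{r}(\sigma,T)$ for $u \in T$. The only Fourier analysis we need is the following estimate, proved in Appendix \ref{appendix}.

\begin{lemma}\label{L2} For $r < \delta$,
\[ \int \sum_{T \in \calD_{r}} r^{n-1} D_{r}(\sigma,T)^{2} \, d\lambda(\sigma) \lesssim \log^{2}(1/\delta) \cdot r^{d - \varepsilon - (n-1) - \kappa}. \]
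\end{lemma}

Now fix $\sigma$. For $x \in K$, let $h(x) \in \delta\Z$ be determined by $h(x) \leq x_{n} - \delta < h(x) + \delta$, and abbreviate
\[ A_{r}(x) := A_{r}^{h(x)}(\sigma,\pi_{\sigma}(x)). \]
This measures the mass in an $r$-tube which starts just behind $x$ and runs towards the observer. We need a simple counting estimate. Suppose that $r \leq \delta$, $T \in \calD_{r}$, and $X \subset K \cap \pi_{\sigma}^{-1}(T)$. Then
\begin{equation}\label{count} \mu(B(x,r)) \geq p \text{ and } A_{r}(x) \leq A \text{ for all } x \in X \quad \Longrightarrow \quad \mu_{\sigma}(X) \lesssim r^{t} \cdot \frac{r^{n-1}A}{p}. \end{equation}
(Read $\mu_{\sigma}$ as an outer measure.) To see this, pick $x_{0} \in X$ with $h(x_{0})$ minimal. All the balls $B(x,r)$, $x \in X$, lie in $\{y_{n} \geq h(x_{0})\}$ and project into $B(\pi_{\sigma}(x_{0}),3nr)$. So their union has $\mu$-measure at most $r^{n-1}A_{r}(x_{0}) \leq r^{n-1}A$. A maximal $2r$-separated subset of $X$ therefore has at most $r^{n-1}A/p$ points, and \eqref{count} follows because $\mu_{\sigma}$ is $t$-Frostman.

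Visibility enters as follows. Let $x \in V_{\sigma}$, $u := \pi_{\sigma}(x)$ and $h := h(x)$. Since $h + 2\delta > x_{n}$, the $\pi_{\sigma}$-projection of the compact set $K \cap \{y_{n} \geq h + 2\delta\}$ does not contain $u$. Hence $A_{r}^{h + 2\delta}(\sigma,u) \to 0$ as $r \to 0$, and telescoping gives
\[ A_{\delta}^{h + 2\delta}(\sigma,u) \leq \sum_{r < \delta} D_{r}(\sigma,u). \]
The slab $\{h \leq y_{n} < h + 2\delta\}$ meets the $\pi_{\sigma}$-preimage of any cube in $\calD_{\delta}$ in a set of diameter $\lesssim \delta$. So it contributes $\lesssim \delta^{d - \varepsilon - (n-1)}$ to $A_{\delta}(x)$. By \eqref{room}, this power of $\delta$ is at most
\[ \theta := \delta^{d - t + 2\varepsilon}. \]
Thus there is a constant $C_{0}$ such that
\begin{equation}\label{visible} A_{\delta}(x) \leq C_{0}\theta + \sum_{r < \delta} D_{r}(\sigma,\pi_{\sigma}(x)), \qquad x \in V_{\sigma}. \end{equation}
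Call a point $x \in V_{\sigma} \cap G_{\delta}$ \emph{good} if $A_{\delta}(x) \leq 2C_{0}\theta$, and \emph{bad} otherwise.

\subsection{The good points} The set $\pi_{\sigma}(K)$ meets $\lesssim \delta^{-(n-1)}$ cubes of $\calD_{\delta}$. Apply \eqref{count} over each of them, with $r = \delta$ and $p = \delta^{d + \varepsilon}$. This gives
\begin{equation}\label{good} \mu_{\sigma}(\{\text{good points}\}) \lesssim \delta^{t} \cdot \theta \cdot \delta^{-d - \varepsilon} = \delta^{\varepsilon}. \end{equation}

\subsection{The bad points} Let $x$ be bad, and abbreviate $D_{r} := D_{r}(\sigma,\pi_{\sigma}(x))$. By \eqref{visible}, we have $\sum_{r < \delta} D_{r} \geq A_{\delta}(x)/2$. Fix $c > 0$ with $c\sum_{r \leq 1} r^{\varepsilon} < \tfrac{1}{2}$. Then there is a largest scale $r < \delta$ such that
\[ D_{r} \geq cr^{\varepsilon}A_{\delta}(x), \]
and we call $x$ \emph{$r$-bad}. The maximality of $r$ yields
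\[ A_{r}(x) \leq A_{\delta}(x) + \sum_{r < \rho < \delta} D_{\rho} + D_{r} \leq 2A_{\delta}(x) + D_{r} \lesssim r^{-\varepsilon}D_{r}. \]
Since $x$ is bad, we also have $D_{r} \gtrsim r^{\varepsilon}\theta$. Therefore
\[ A_{r}(x) \lesssim r^{-2\varepsilon}\theta^{-1}D_{r}^{2}. \]
Applying \eqref{count} over each $T \in \calD_{r}$, with $p = r^{s + \varepsilon}$, we find that
\begin{equation}\label{bad} \mu_{\sigma}(\{r\text{-bad points}\}) \lesssim r^{t - s - 3\varepsilon}\theta^{-1} \sum_{T \in \calD_{r}} r^{n-1}D_{r}(\sigma,T)^{2}. \end{equation}
Note that $\theta^{-1} \leq r^{t - d - 2\varepsilon}$, because $d \geq t$ and $r < \delta$. By Lemma \ref{L2}, the $\lambda$-integral of the right hand side of \eqref{bad} is
\[ \lesssim \log^{2}(1/\delta) \cdot r^{2t - s - (n-1) - \kappa - 6\varepsilon} = \log^{2}(1/\delta) \cdot r^{4\varepsilon}. \]
Summing over $r < \delta$ and adding \eqref{good}, we get
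\[ \mu(G_{\delta}) = \int \mu_{\sigma}(V_{\sigma} \cap G_{\delta}) \, d\lambda(\sigma) \lesssim \delta^{\varepsilon} + \log^{2}(1/\delta) \cdot \delta^{4\varepsilon} \lesssim \delta^{\varepsilon}. \]
This proves \eqref{goal}, and hence Theorem \ref{main}.

\section{Sharpness of the main result}

Let $1 < t \leq s \leq 2$, and assume that $\alpha := 2 + s - 2t \leq 1$. We will construct a compact set $K \subset \R^{2}$ with $\Pd K \leq s$, and a set $\Sigma \subset [0,1]$ with $\Hd \Sigma \geq \alpha$, such that
\begin{equation}\label{sharpGoal} \Hd \vis_{\sigma}(K) \geq t, \qquad \sigma \in \Sigma. \end{equation}
Moreover, $\Sigma = [0,1]$ if $\alpha = 1$. This suffices for Theorem \ref{sharp}. Indeed, by Remark \ref{product}, multiplying $K$ by $[0,1]^{n-2}$ adds $n - 2$ to each of $s,t,\alpha$. Theorem \ref{main} then forces equality in the bounds for the packing dimension and for the dimension of the set of directions.

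\subsection{The construction} Fix a large absolute constant $j_{0}$, and let
\[ N_{j} := (j + j_{0})!, \qquad L_{j} := \lfloor N_{j-1}^{1/2} \rfloor, \qquad w_{j} := \lceil \log_{2} N_{j} \rceil + 8. \]
Then $w_{j} = o(L_{j})$, $L_{j} = o(N_{j-1})$ and $N_{j-1} = o(N_{j})$. For $j \geq 1$, \emph{stage $j$} means the integers in $(N_{j-1},N_{j}]$. Fill the interval $(N_{j-1} + L_{j},N_{j} - 2N_{j-1}]$ from the left with as many consecutive groups of $L_{j}$ integers as possible. In each group, mark three \emph{runs} of consecutive integers, of lengths
\[ \lfloor (1 - \alpha)(L_{j} - 15) \rfloor, \quad \lfloor (s - t)(L_{j} - 15) \rfloor, \quad \lfloor (s - t)(L_{j} - 15) \rfloor, \]
each followed in the group by five unmarked integers. There is room for this, because $(1 - \alpha) + 2(s - t) = s - 1 \leq 1$. Let $\calP,\calQ,\calR \subset \N$ be the unions of all the first, second and third runs, respectively. These sets have densities $1 - \alpha$, $s - t$ and $s - t$. Note that $(1 - \alpha) + (s - t) = t - 1$.

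List the finite binary words as $W_{1},W_{2},\ldots$ in order of length, so that $|W_{j}| \leq j$. A sequence $\omega \in \{0,1\}^{\N}$ is \emph{$j$-thin} if it begins with $W_{j}$. Let $\Omega$ be the compact set of sequences $\omega$ such that
\begin{itemize}
\item $\omega_{i} = 0$ for $i \notin \calP \cup \calQ \cup \calR$, and
\item if $\omega$ is $j$-thin, then $\omega_{i} = 0$ for all $i \in \calR$ in stage $j$.
\end{itemize}
For $\omega \in \Omega$, define
\[ p(\omega) := 1 + \sum_{i \in \calP} \omega_{i}2^{-i}, \qquad q(\omega) := 1 + \sum_{i \in \calQ \cup \calR} \omega_{i}2^{-i}, \qquad x(\omega) := \frac{p(\omega)}{q(\omega)}. \]
Thus $p,q \in [1,1.01]$. Suppose that $\omega,\omega'$ first differ in a run which ends at $i$. Then one of the numbers $|p(\omega) - p(\omega')|$ and $|q(\omega) - q(\omega')|$ is at least $2^{-i} - 2^{-i-5}$, and the other is at most $2^{-i-5}$. Hence $|x(\omega) - x(\omega')| \gtrsim 2^{-i}$. In particular, $\omega \mapsto x(\omega)$ is injective, and
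\begin{equation}\label{holder} |x(\omega) - x(\omega')| \lesssim 2^{-k} \quad \Longrightarrow \quad \omega_{i} = \omega_{i}' \text{ for } i \leq k - o(k). \end{equation}
Now set
\[ K := \{(x(\omega),y) : \omega \in \Omega, \, y \in [0,3], \text{ and } \dist(2^{N_{j}}q(\omega)y,\Z) \geq \tfrac{1}{4} \text{ whenever $\omega$ is $j$-thin}\}. \]
This set is compact. The upper box dimension of $x(\Omega)$ is at most the density $s - 1$ of $\calP \cup \calQ \cup \calR$, so $\Pd K \leq s$.

To define $\Sigma$, write
\[ \calA^{(j)} := \{l \in (N_{j-1} + 10,N_{j}] : N_{j} < i + l \leq N_{j} + w_{j} \text{ for some } i \in \calA\} \]
for $\calA \subset \N$, and put
\[ Z_{j} := \calP^{(j)}, \qquad Z_{j}' := (\calQ \cup (\calR \cap [1,N_{j-1}]))^{(j)}. \]
For $k$ in stage $j$, we have
\begin{equation}\label{zeros} \begin{aligned} |Z_{j} \cap [1,k]| & \leq (1 - \alpha)(k - N_{j-1}) + o(k), \\ |Z_{j}' \cap [1,k]| & \leq (s - t)(k - N_{j-1}) + o(k). \end{aligned} \end{equation}
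Indeed, the runs of stage $j$ contribute their reflections, each lengthened by at most $w_{j} = o(L_{j})$. The indices $i \leq N_{j-1}$ only contribute integers $l > N_{j} - N_{j-1}$, and there are $o(N_{j})$ of those. Let
\[ \Sigma := \Big\{\sum_{l \geq 1} \sigma_{l}2^{-l} : \sigma_{l} \in \{0,1\}, \text{ and } \sigma_{l} = 0 \text{ for } l \in \textstyle\bigcup_{j} Z_{j}\Big\}. \]
By \eqref{zeros}, the unrestricted digits have lower density at least $\alpha$, so $\Hd \Sigma \geq \alpha$. If $\alpha = 1$, then $\calP = \emptyset$ and $\Sigma = [0,1]$.

\subsection{Finding visible points} Fix $\sigma \in \Sigma$, with digits as above. We will produce a random point of $\vis_{\sigma}(K)$. First choose $\omega \in \Omega$ digit by digit, tossing a fair coin whenever the digit is not required to vanish. Then choose the binary digits of a number $u = \sum_{l} u_{l}2^{-l} \in [0,1]$ as follows.
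\begin{itemize}
\item If $\omega$ is not $j$-thin, set $u_{l} := 0$ for $l \in Z_{j}'$.
\item For $j \geq 1$, choose the ten digits $u_{l}$ with $N_{j} < l \leq N_{j} + 10$, depending on $\sigma$, $\omega$ and the earlier digits, so that the following holds whatever the later digits are:
\begin{align} \dist(2^{N_{j}}(\sigma p(\omega) + uq(\omega)),\Z) & \geq \tfrac{1}{4} && \text{if $\omega$ is $j$-thin}, \label{in} \\ \dist(2^{N_{j}}(\sigma + u),\Z) & \leq \tfrac{1}{100} && \text{if $\omega$ is not $j$-thin}. \label{out} \end{align}
\item Toss a fair coin for every other digit.
\end{itemize}
The second step is possible because those ten digits move $2^{N_{j}}u$ across a unit interval in steps of $2^{-10}$, while the later digits move it by at most $2^{-10}$. By \eqref{in},
\[ z := (x(\omega),\sigma x(\omega) + u) \in K. \]

I claim that $z$ is the only point of $K$ on the line $y = \sigma x + u$. Let $\omega' \in \Omega \setminus \{\omega\}$, and write $p' := p(\omega')$, $q' := q(\omega')$ and $y' := \sigma x(\omega') + u$. Choose $j$ so that $\omega'$ is $j$-thin, but $\omega$ is not. We have
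\begin{equation}\label{expand} q'y' = (\sigma + u) + \sigma(p' - 1) + u(q' - 1). \end{equation}
Split the sum $u(q' - 1) = \sum_{i \in \calQ \cup \calR} \sum_{l} \omega_{i}'u_{l}2^{-i-l}$ into four parts.
\begin{enumerate}
\item The terms with $i + l \leq N_{j}$ lie in $2^{-N_{j}}\Z$.
\item The terms with $l > N_{j}$ add up to at most $2^{-N_{j}}(q' - 1) \leq 2^{-N_{j}}/100$.
\item The terms with $l \leq N_{j}$ and $i + l > N_{j} + w_{j}$ add up to at most $N_{j}2^{-N_{j} - w_{j}} \leq 2^{-N_{j} - 8}$.
\item The terms with $l \leq N_{j} < i + l \leq N_{j} + w_{j}$ vanish. If $l \leq N_{j-1} + 10$, then $N_{j} - 2N_{j-1} < i \leq N_{j} + w_{j}$, and there are no runs in this range. Otherwise $i \leq N_{j}$. Since $\omega'$ is $j$-thin, $\omega_{i}' = 1$ then forces $i \in \calQ$ or $i \leq N_{j-1}$. So $l \in Z_{j}'$, and $u_{l} = 0$.
\end{enumerate}
The same argument applies to $\sigma(p' - 1)$, with $Z_{j}$ in place of $Z_{j}'$. Together with \eqref{out} and \eqref{expand}, this gives $\dist(2^{N_{j}}q'y',\Z) < \tfrac{1}{4}$. Thus $(x(\omega'),y') \notin K$, and the claim is proved.

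It remains to estimate the probability that $z$ lies in a given disc of radius $2^{-k}$. By \eqref{holder}, this event determines the first $k - o(k)$ digits of $\omega$, and in particular which of the stages meeting $[1,k]$ are thin. It also leaves $O(1)$ possibilities for the first $k$ digits of $u$. We count the coin tosses among these digits. In a thin stage, their density is $t - 1$ for $\omega$, and $1$ for $u$. In any other stage, their density is $s - 1$ for $\omega$, and at least $1 - (s - t)$ for $u$, by \eqref{zeros}. The sum is at least $t$ in both cases. So there are at least $tk - o(k)$ tosses, uniformly in the disc, and the probability is at most $2^{-tk + o(k)}$. The mass distribution principle now gives \eqref{sharpGoal}, and Theorem \ref{sharp} follows.

\begin{remark} Every $\omega \in \Omega$ is $j$-thin for infinitely many $j$, and the part of $K$ above the $j$-thin sequences can be covered by $2^{(t + o(1))N_{j}}$ squares of side-length $2^{-N_{j}}$. Hence $\Hd K = t$. In particular, $\Pd K$ cannot be replaced by $\Hd K$ in \eqref{ae}. \end{remark}

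\section{Regular sets and continua}

This section proves Theorems \ref{thmRegular} and \ref{thmConnected}. Let
\[ S := [0,1] \times [-1,1], \qquad U := [0,1]^{2}, \qquad o := (0,-1). \]
A \emph{ray with slope $\sigma$} is a set $\{z + r(1,\sigma) : r \geq 0\}$. The \emph{$\sigma$-shadow} of a set is its image under $(x,y) \mapsto y - \sigma x$. A \emph{block map of width $a$} is an affine map
\[ g(x,y) = (ax + \xi, \, by + \tau ax + \eta), \]
where $\xi \in a\Z$, $0 < b \leq a$, and $I(g) := [\tau,\tau + b/a) \subset [0,1)$. We call $\xi$ the \emph{column}, $b$ the \emph{height}, and $g(S)$ the \emph{block} of $g$. Note that $g$ sends rays with slope $\sigma' \in [0,1)$ to rays with slope $\tau + \sigma' b/a \in I(g)$.

A \emph{configuration of width $a$} is a pair $(\calG,T)$ of the following kind.
\begin{itemize}
\item $\calG$ is a finite family of block maps of width $a$, whose blocks are disjoint and lie in $[a,1] \times [0,1]$.
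\item $T \subset U$ is either empty, or a continuum which contains the origin and all the points $g(o)$, $g \in \calG$.
\end{itemize}
A map $g \in \calG$ is \emph{free} for $\sigma$ if $\sigma \in I(g)$, and every ray with slope $\sigma$ starting in $g(U)$ avoids $T$ and all the other blocks. The configuration is \emph{$M$-visible} if at least $M$ maps are free for each $\sigma \in [0,1)$.

\subsection{Iterating a configuration}

\begin{proposition}\label{iterate} Let $(\calG,T)$ be an $M$-visible configuration of width $a_{0}$, with $M \in \N$. There are numbers
\[ t_{m} = 1 + \frac{\log(Ma_{0}/4) + o(1)}{\log m}, \qquad s_{m} = 1 + \frac{\log(|\calG|a_{0}/2) + o(1)}{\log m} \qquad (m \to \infty) \]
such that the following holds for all large $m \in \N$.
\begin{enumerate}
\item[(a)] For every $s \in (1,2]$ with $s > s_{m}$, there is a compact $s$-regular set $K \subset \R^{2}$ with $\Hd \vis_{\sigma}(K) \geq t_{m}$ for all $\sigma \in [0,1)$.
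\item[(b)] If $T \neq \emptyset$, there is a continuum $K \subset \R^{2}$ with $\Hd \vis_{\sigma}(K) \geq t_{m}$ for all $\sigma \in [0,1)$.
\end{enumerate}
\end{proposition}

\begin{proof} \emph{Step 1: spreading the columns.} Let $m \geq 1/a_{0}$. Translate $(\calG,T)$ by the vectors $(ja_{0},4j)$, $0 \leq j < m$. For $\sigma \in [0,1)$, the corresponding translates of $U$ have disjoint $\sigma$-shadows, so the copies do not obstruct each other. If $T \neq \emptyset$, add the segment which joins the $m$ translates of the origin. All the blocks lie strictly to the right of the line $x = a_{0}y/4$, and hence so do the rays with slopes in $[0,1)$ which start in them. So the new segment obstructs nothing. Finally, dilate everything by $1/(4m)$, and, if $T \neq \emptyset$, add the segment $\{0\} \times [-1,0]$.

The result is a family $\calG'$ of block maps of width $a := a_{0}/(4m)$, with disjoint blocks in $U$, and a set $T' \subset S$. If $T \neq \emptyset$, then $T'$ is a continuum which contains $o$ and all the points $g(o)$, $g \in \calG'$. The $m$ copies of any one map of $\calG$ have distinct columns. Therefore:
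\begin{enumerate}
\item[(i)] $\calG'$ uses at most $m + 1/a_{0} \leq 2m$ columns, and each of them at most $|\calG|$ times.
\item[(ii)] For every $\sigma \in [0,1)$, there is a family $\calF(\sigma) \subset \calG'$ of $mM$ maps which are free for $\sigma$ (relative to $\calG'$ and $T'$), and which uses each column at most $M$ times.
\end{enumerate}
Let $b_{0}$ be the smallest height in $\calG$, and define
\[ t_{m} := \frac{\log m}{\log(4m/a_{0})} + \frac{\log M}{\log(4m/b_{0})}, \qquad s_{m} := \frac{\log(2m|\calG|)}{\log(4m/a_{0})}. \]
These numbers have the stated asymptotics. From now on, implicit constants may depend on $\calG'$.

\emph{Step 2: the self-affine set.} For a word $w = (g_{1},\ldots,g_{k})$ in $\calG'$, let $g_{w} := g_{1} \circ \cdots \circ g_{k}$, and let $b_{w}$ be the product of the heights. The set $g_{w}(S)$ is a parallelogram with vertical sides of length $2b_{w}$ and horizontal extent $a^{k} \geq b_{w}$, and its other sides have slope in $[0,1)$. Let $K_{0} \subset U$ be the attractor of $\calG'$. Each point of $K_{0}$ has a unique \emph{address} $(g_{1},g_{2},\ldots)$.

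We count with approximate squares, as for Bedford--McMullen carpets \cite{Mc}. For $r \in (0,1)$, let $\calW(r)$ consist of the minimal words $w$ with $b_{w} \leq r$, and let $l(r)$ be the least integer with $a^{l(r)} \leq r$. Then
\begin{equation}\label{length} \frac{\log(1/r)}{\log(4m/b_{0})} \leq |w| \leq l(r), \qquad w \in \calW(r). \end{equation}
The parallelograms $g_{w}(S)$, $w \in \calW(r)$, are disjoint, and each one which meets $B(z,r)$ covers area $\gtrsim r^{2}$ of $B(z,2r)$. Also, the first $l$ columns of an address confine the $x$-coordinate to an interval of length $a^{l}$, and these intervals have disjoint interiors. Consequently:
\begin{enumerate}
\item[($\ast$)] The addresses of the points in $K_{0} \cap B(z,r)$ have $O(1)$ different prefixes in $\calW(r)$, and $O(1)$ different sequences of first $l(r)$ columns.
\end{enumerate}
It follows that
\begin{equation}\label{assouad} K_{0} \cap B(z,r) \text{ can be covered by } \lesssim (r/\rho)^{s_{m}} \text{ discs of radius } \rho, \qquad 0 < \rho < r < 1. \end{equation}
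Indeed, fix one prefix $w$ and one column sequence from ($\ast$), and let $j := l(\rho/r)$. Specify the next $j$ columns, and then the $j$ letters which follow $w$. The columns of these letters are already known, since $|w| \leq l(r)$. By (i), there are at most $(2m|\calG|)^{j} \lesssim (r/\rho)^{s_{m}}$ choices. Each choice determines a set of horizontal extent at most $\rho$ inside a parallelogram with vertical sides of length at most $2\rho$. Such a set has diameter $\lesssim \rho$.

\emph{Step 3: visible points.} Fix $\sigma_{0} = \sigma \in [0,1)$. Recursively, choose $g_{k}$ uniformly at random from $\calF(\sigma_{k-1})$, and let $\sigma_{k} \in [0,1)$ be the slope which $g_{k}$ sends to $\sigma_{k-1}$. Let $z \in K_{0}$ be the point with address $(g_{1},g_{2},\ldots)$. By (ii), given the past, any particular letter has probability at most $1/(mM)$, and any particular column has probability at most $1/m$. By ($\ast$) and \eqref{length}, the probability that $z$ lies in a given disc of radius $r$ is
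\[ \lesssim \max_{w \in \calW(r)} (mM)^{-|w|}m^{-(l(r) - |w|)} = \max_{w \in \calW(r)} m^{-l(r)}M^{-|w|} \lesssim r^{t_{m}}. \]
So the set $X_{\sigma}$ of possible outcomes $z$ satisfies $\Hd X_{\sigma} \geq t_{m}$.

Let $\ell$ be the ray with slope $\sigma$ starting from $z \in X_{\sigma}$, and let $H := [0,1] \times [-1,0)$. I claim that
\begin{equation}\label{avoid} \ell \cap K_{0} = \{z\} \quad \text{and} \quad \ell \cap g_{w}(H \cup T') = \emptyset \text{ for every word } w, \end{equation}
including the empty word. If $w = (g_{1},\ldots,g_{k})$ is a prefix of the address of $z$, then $g_{w}^{-1}(\ell)$ is a ray with slope $\sigma_{k}$ which starts in $g_{k+1}(U)$. This ray avoids $H$, because it starts in $U$ and $\sigma_{k} \geq 0$. It avoids $T'$ and the blocks other than $g_{k+1}(S)$, because $g_{k+1}$ is free for $\sigma_{k}$. It follows that $\ell$ avoids all of $g_{v}(S)$ whenever $v$ is not a prefix of the address of $z$. This proves \eqref{avoid}.

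\emph{Step 4: proof of (b).} Let $K := K_{0} \cup \bigcup_{w} g_{w}(T')$. For $g \in \calG'$, the continua $g_{w}(T')$ and $g_{w}(g(T'))$ share the point $g_{w}(g(o))$. So $\bigcup_{w} g_{w}(T')$ is connected, and $K$ is its closure. By \eqref{avoid}, we have $X_{\sigma} \subset \vis_{\sigma}(K)$ for all $\sigma \in [0,1)$.

\emph{Step 5: proof of (a).} Fix a compact $s$-regular set $Y \subset \R^{2}$. For $k \geq 1$, let $Z_{k}$ be a maximal $2^{-k}$-separated subset of $K_{0}$. Given $z \in Z_{k}$, let $w \in \calW(2^{-k})$ be the prefix of its address. The parallelogram $g_{w}(H)$ is disjoint from $K_{0}$, since $K_{0} \cap g_{w}(S) = g_{w}(K_{0}) \subset g_{w}(U)$. It contains a disc of radius $\sim 2^{-k}$ at distance $\lesssim 2^{-k}$ from $z$. Inside the concentric disc of half the radius, place a similar copy $Y_{k,z}$ of $Y$ with diameter $\sim 2^{-k}$. All the points of this \emph{piece} are at distance $\sim 2^{-k}$ from $K_{0}$. The set
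\[ K := K_{0} \cup \bigcup_{k,z} Y_{k,z} \]
is compact, and $X_{\sigma} \subset \vis_{\sigma}(K)$ for all $\sigma \in [0,1)$ by \eqref{avoid}.

To check regularity, let $\mu := \sum_{k,z} \calH^{s}|_{Y_{k,z}}$, $y \in K$ and $0 < r \leq \diam K$. Let $C$ be a large constant. By \eqref{assouad} and $s > s_{m}$, the pieces with $2^{-k} \leq Cr$ which meet $B(y,r)$ have total mass
\[ \lesssim \sum_{2^{-k} \leq Cr} (2^{k}r)^{s_{m}}2^{-ks} \lesssim r^{s}. \]
If a piece with $2^{-k} > Cr$ meets $B(y,r)$, then $2^{-k} \sim \dist(y,K_{0})$. There are $O(1)$ such pieces, and each gives mass $\lesssim r^{s}$ to the disc. Thus $\mu(B(y,r)) \lesssim r^{s}$. Conversely, if $\dist(y,K_{0}) \leq r/2$, then $B(y,r)$ contains a piece of diameter $\sim r$. Otherwise $y$ lies in a piece of diameter $\gtrsim r$. In both cases $\mu(B(y,r)) \gtrsim r^{s}$. \end{proof}

\subsection{Combs} By Proposition \ref{iterate}(b), Theorem \ref{thmConnected} follows from the next lemma, applied with $L$ so large that $Ma_{0} > 4$. In the rest of this section, implicit constants are absolute.

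\begin{lemma}\label{combs} For every $L \in \N$, there is an $M$-visible configuration $(\calG,T)$ of some width $a_{0}$ such that $T \neq \emptyset$ and $Ma_{0} \gtrsim L$. \end{lemma}

\begin{proof} We work at a larger scale, and dilate at the end. Let $N := 2^{L}$ and $a := 1/(1000N)$. Let $T$ be the union of the segment $\{0\} \times [0,4N + 1]$ and the \emph{teeth}
\[ \{(x, \, \tfrac{j}{N}x + 2(j + N) + 1 + \tfrac{i}{N}) : 0 \leq x \leq 1\}, \qquad -N \leq j < N, \; 0 \leq i < N. \]
Thus there are $N$ teeth with each slope $j/N$, and the vertical gap between any two teeth is at least $1/N$. For $0 \leq k < L$, write
\[ \theta_{k} := 2^{k}/N \leq \tfrac{1}{2}, \qquad J_{k} := [1 - 2^{-k-2},1 - 2^{-k-3}]. \]
Consider a tooth with slope $j/N$, and an index $k$ for which
\[ I := [\tfrac{j}{N} + \theta_{k},\tfrac{j}{N} + 2\theta_{k}) \cap [0,1) \neq \emptyset. \]
For each $\xi \in 10a\Z$ with $[\xi,\xi + 10a] \subset J_{k}$, take the block map $g$ of width $a$ and column $\xi$ such that $I(g) = I$ and $g(o)$ lies on the tooth. Say that $g$ has \emph{class} $k$. There are $\gtrsim 2^{-k}/a$ such maps for the given tooth and class.

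Measure elevation vertically from the tooth. A block of class $k$ has height $b \leq a\theta_{k}$, so its points have elevation in $[0,4a\theta_{k}] \subset [0,2a]$. In particular, all the blocks are disjoint.

I claim that each map $g$, say of class $k$ and column $\xi$, is free for every $\sigma \in I(g)$. A ray with slope $\sigma$ from $g(U)$ starts at positive elevation, and its elevation grows at a rate in $[\theta_{k},2\theta_{k})$. Hence:
\begin{itemize}
\item For $x \geq \xi + 10a$, its elevation exceeds $9a\theta_{k}$. So it passes above the later blocks of classes $k$ and $k + 1$ on the same tooth.
\item Beyond $J_{k+1}$, its elevation exceeds $\theta_{k}2^{-k-4} = 1/(16N) > 2a$. So it passes above the blocks of all higher classes.
\item For $x \leq 1$, its elevation is at most $2a + 2\theta_{k}2^{-k-2} < 1/N$. So it stays below the next tooth.
\end{itemize}
There is nothing to hit in $\{x > 1\}$, and the claim follows.

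For given $\sigma \in [0,1)$ and $k$, there are $2^{k}$ indices $j \in [-N,N)$ with $\sigma - j/N \in [\theta_{k},2\theta_{k})$. So the number of maps free for $\sigma$ is
\[ \gtrsim \sum_{k = 0}^{L-1} 2^{k} \cdot N \cdot \frac{2^{-k}}{a} = \frac{LN}{a}. \]
A dilation by $1/(5N)$ produces the required configuration, with $a_{0} = a/(5N)$. \end{proof}

\subsection{Venetian blinds} The combs already give the first claim of Theorem \ref{thmRegular}. For the constant $\tfrac{1}{2}$, we need a more efficient configuration.

\begin{lemma}\label{blinds} For every large even integer $A$, there is an $M$-visible configuration $(\calG,\emptyset)$ of some width $a_{0}$ such that $Ma_{0} \gtrsim A$ and $|\calG|a_{0} \lesssim A^{2}$. \end{lemma}

\begin{proof} Let $D := A^{3}$, $L := 1 + 3D/2$ and $\varepsilon_{l} := (D + 2)^{-l}$. Then $e^{-4} \leq D^{L}\varepsilon_{L} \leq 1$. Let $c_{1},\ldots,c_{L}$ be the sequence which starts at $c_{1} = 0$, descends to $-A/2$, and then climbs to $A/2$, always in steps of size $A^{-2}$. For $v \in \{0,\ldots,D - 1\}^{L}$ and $\theta \in [-1,1]$, define
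\[ u(v) := \sum_{l} v_{l}\varepsilon_{l}, \qquad h(v) := \sum_{l} c_{l}v_{l}\varepsilon_{l}, \qquad \Phi_{\theta}(v) := u(v) - \theta h(v). \]
Since $\sum_{k > l} (D - 1)\varepsilon_{k} \leq \varepsilon_{l}$ and $c_{1} = 0$, we have $u(v) \in [0,1]$ and $|h(v)| \leq A^{-2}$. The maps $\Phi_{\theta}$ have two properties.
\begin{enumerate}
\item[(B1)] If $0 \leq \theta \leq 1/A$, then the $D^{L}$ numbers $\Phi_{\theta}(v)$ are $(\varepsilon_{L}/2)$-separated.
\item[(B2)] If $2/A \leq |\theta| \leq 1$, then the numbers $\Phi_{\theta}(v)$ can be covered by intervals which have length $\geq A\varepsilon_{L}$ each, and total length $\lesssim A^{-2}$.
\end{enumerate}
To prove these, write $\Phi_{\theta}(v) = \sum_{l} v_{l}e_{l}$, where $e_{l} := (1 - \theta c_{l})\varepsilon_{l}$. In the situation of (B1), we have $1 - \theta c_{l} \geq \tfrac{1}{2}$, so
\[ \frac{1 - \theta c_{l+1}}{1 - \theta c_{l}} \leq 1 + \frac{2}{D}, \quad \text{and hence} \quad De_{l+1} \leq e_{l}. \]
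Thus $\sum_{k > l} (D - 1)e_{k} \leq e_{l} - e_{L}$. It follows that distinct $v$ give values at distance at least $e_{L} \geq \varepsilon_{L}/2$. In the situation of (B2), choose $l$ with $|c_{l} - 1/\theta| \leq A^{-2}$, so that $|e_{l}| \leq A^{-2}\varepsilon_{l}$. Once $v_{1},\ldots,v_{l-1}$ are fixed, $\Phi_{\theta}(v)$ is confined to an interval of length $\sim A^{-2}D\varepsilon_{l} + A\varepsilon_{l} \sim A\varepsilon_{l}$. These $D^{l-1}$ intervals have total length $\lesssim A/D = A^{-2}$.

Now let $b := \varepsilon_{L}/10$ and $a := Ab$. For $0 \leq k < A$, let $[k] \in \{0,1,2\}$ be the residue of $k$ modulo $3$. Define
\[ g_{k,v}(x,y) := \big(ax + \xi_{v}, \; by + \tfrac{k}{A}(ax + \xi_{v}) + u(v) + 10[k]\big), \qquad \xi_{v} := a\lfloor h(v)/a \rfloor. \]
This is a block map of width $a$, with $I(g_{k,v}) = [k/A,(k + 1)/A)$. If $\sigma \in [0,1)$ and $\theta := \sigma - k/A$, then the $\sigma$-shadow of its block lies within distance $b + |\theta|a \leq 2a$ of the point $\Phi_{\theta}(v) + 10[k]$.

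Fix $\sigma \in [0,1)$, and let $k$ satisfy $\sigma \in [k/A,(k + 1)/A)$. The shadows of the $D^{L}$ blocks $g_{k,v}(S)$ lie in intervals of radius $2b$, which are disjoint by (B1). They are also disjoint from the shadows of the blocks $g_{k',v'}(S)$ with $[k'] \neq [k]$. If $k' \neq k$ and $[k'] = [k]$, then $|\sigma - k'/A| \geq 2/A$, and (B2) applies to $k'$. Enlarging the intervals in (B2) by $4a \leq A\varepsilon_{L}$ changes their lengths by a bounded factor only. So, by (B1), each such $k'$ accounts for intersections with the shadows of $\lesssim A^{-2}/\varepsilon_{L} \sim D^{L}/A^{2}$ blocks $g_{k,v}(S)$. There are fewer than $A$ indices $k'$. Therefore, for $A$ large, at least $D^{L}/2$ of the blocks $g_{k,v}(S)$ have a $\sigma$-shadow which is disjoint from that of every other block.

Keep only the maps which have this last property for at least one $\sigma$. Their blocks are disjoint, and they lie in $[-\tfrac{1}{2},\tfrac{1}{2}] \times [-1,22]$. Translate them by a vector $(\xi,1)$ with $\xi \in a\Z \cap [1,2]$, and dilate by $1/30$. The result is an $M$-visible configuration with $a_{0} = a/30$, $M \geq D^{L}/2$ and $|\calG| \leq AD^{L}$. Since $D^{L}a \sim A$, the lemma follows. \end{proof}

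\begin{proof}[Proof of Theorem \ref{thmRegular}] Apply Proposition \ref{iterate}(a) to the configuration of Lemma \ref{blinds}. Given $\varepsilon > 0$, we may fix $A$ so large that $Ma_{0} > 4$ and
\[ \lim_{m \to \infty} \frac{t_{m} - 1}{s_{m} - 1} = \frac{\log(Ma_{0}/4)}{\log(|\calG|a_{0}/2)} \geq \frac{\log A - O(1)}{2\log A + O(1)} > \frac{1}{2} - \varepsilon. \]
For any $s \in (1,2]$, all large $m$ satisfy $s_{m} < s$ and $t_{m} > 1$. This proves the first claim. For the second, fix a large $m_{0}$, and let $m \geq m_{0}$ be minimal with $s_{m} < s$. As $s \to 1$, we have $m \to \infty$ and $(s_{m} - 1)/(s - 1) \to 1$, because $(s_{m} - 1)/(s_{m-1} - 1) \to 1$. Hence $t_{m} - 1 \geq (\tfrac{1}{2} - \varepsilon)(s - 1)$ for $s$ close enough to $1$. \end{proof}

\appendix

\section{An estimate for truncated projections}\label{appendix}

This appendix proves Lemma \ref{L2}. The argument combines Falconer's estimate \cite{F82} with the Rademacher--Menshov decomposition. Write $\beta := d - \varepsilon - (n-1) - \kappa$. Then $0 < \beta \leq 1$, by \eqref{room} and $t \leq d \leq n$.

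\begin{proof}[Proof of Lemma \ref{L2}] Let $\nu$ be a restriction of $\mu$, with total mass $\|\nu\| \leq 1$. For $R \geq 1$, the Frostman condition gives the standard bound
\begin{equation}\label{ball} \int_{|\zeta| \leq R} |\hat{\nu}(\zeta)|^{2} \, d\zeta \lesssim R^{n}\int \nu(B(x,1/R)) \, d\nu(x) \lesssim R^{n - d + \varepsilon}\|\nu\|, \end{equation}
see \cite[Section 3.8]{Ma}. The Fourier transform of $\pi_{\sigma}\nu$ at $\xi \in \R^{n-1}$ equals $\hat{\nu}(\xi,-\sigma \cdot \xi)$. Suppose that $|\xi| \sim R$. The set of those $\sigma$ in the unit ball for which $\sigma \cdot \xi$ lies in a given unit interval can be covered by $\lesssim R^{n-2}$ balls of radius $1/R$. So it has $\lambda$-measure $\lesssim R^{n - 2 - \alpha} = R^{\kappa - 1}$. Moreover, $\eta \mapsto \hat{\nu}(\xi,\eta)$ is the Fourier transform of a complex measure on $[0,1]$. Hence $|\hat{\nu}(\xi,\cdot)|^{2}$ is dominated by its convolution with a fixed rapidly decaying function. It follows that
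\[ \int |\hat{\nu}(\xi,-\sigma \cdot \xi)|^{2} \, d\lambda(\sigma) \lesssim R^{\kappa - 1}\int_{\R} |\hat{\nu}(\xi,\eta)|^{2}(1 + |\eta|/R)^{-2n} \, d\eta. \]
Integrating over $|\xi| \sim R$, and using \eqref{ball} at the radii $2^{j}R$, we get
\begin{equation}\label{annulus} \iint_{|\xi| \sim R} |\widehat{\pi_{\sigma}\nu}(\xi)|^{2} \, d\xi \, d\lambda(\sigma) \lesssim R^{\kappa - 1 + n - d + \varepsilon}\|\nu\| = R^{-\beta}\|\nu\|. \end{equation}

Let $F_{\sigma}^{\nu} := (\varphi_{r} - \varphi_{2r}) \ast \pi_{\sigma}\nu$. The multiplier $\hat{\varphi}(r\xi) - \hat{\varphi}(2r\xi)$ is $O(r|\xi|)$, and it vanishes unless $|\xi| \lesssim 1/r$. In particular, $|F_{\sigma}^{\nu}|^{2}$ is dominated by its convolution with a rapidly decaying kernel at scale $r$. By Plancherel's theorem and \eqref{annulus}, summing over dyadic $R$,
\begin{equation}\label{single} \begin{aligned} \int \sum_{T \in \calD_{r}} r^{n-1}\sup_{T} |F_{\sigma}^{\nu}|^{2} \, d\lambda(\sigma) & \lesssim \int \|F_{\sigma}^{\nu}\|_{2}^{2} \, d\lambda(\sigma) \\ & \lesssim \Big(r^{2} + \sum_{1 \leq R \lesssim 1/r} (rR)^{2}R^{-\beta}\Big)\|\nu\| \lesssim r^{\beta}\|\nu\|. \end{aligned} \end{equation}

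Finally, let $\mathcal{J}$ be the dyadic subintervals of $[0,1)$ of length at least $\delta$, and write $\mu_{J} := \mu|_{\{y_{n} \in J\}}$. For $h \in \delta\Z$, the set $[h,\infty) \cap [0,1)$ is a disjoint union of $\lesssim \log(1/\delta)$ intervals in $\mathcal{J}$. By the Cauchy--Schwarz inequality,
\[ D_{r}(\sigma,T)^{2} \lesssim \log(1/\delta)\sum_{J \in \mathcal{J}} \sup_{T} |F_{\sigma}^{\mu_{J}}|^{2}. \]
Apply \eqref{single} to each $\mu_{J}$. Since $\sum_{J \in \mathcal{J}} \|\mu_{J}\| \lesssim \log(1/\delta)$, the lemma follows. \end{proof}

\end{document}
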